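# A random symmetric sign matrix is singular with probability $(1/2+o(1))^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture that a uniformly random symmetric $n\times n$ matrix with entries $\pm1$ is singular with probability $(1/2+o(1))^n$. More generally, for fixed $k$ its corank is at least $k$ with probability $(1/2+o(1))^{kn}$. For every fixed $p\neq1/2$ we determine, up to a factor $1+o(1)$, the probability that the adjacency matrix of $G(n,p)$ is singular. The proof uses the arithmetic of the cokernel and the reverse Minkowski theorem in place of decoupling.

## 1. Introduction

### Previous results

For matrices with independent entries, invertibility is now well understood. Kahn, Komlós and Szemerédi [KKS] showed that a random sign matrix is singular with exponentially small probability. Rudelson [Rud] and Rudelson–Vershynin [RV] bounded the norm of the inverse. Building on their method, Tikhomirov [Tik] obtained the singularity probability $(1/2+o(1))^n$. Exact asymptotics are due to Jain, Sah and Sawhney [JSS] for non-uniform discrete entries, and to Hu, Song and Wu [HSW] for uniform ones.

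For symmetric sign matrices the same rate $(1/2+o(1))^n$ is a long-standing conjecture; see [FJ, Vu]. Costello, Tao and Vu [CTV] proved that the probability tends to zero. Their bound was improved in [Ng, Ver, FJ, CMMM, CJMS1]. The best previous bound is $e^{-cn}$, for a small constant $c>0$, due to Campos, Jenssen, Michelen and Sahasrabudhe [CJMS2]. Extending work of Han [Han], Liang, Yu and Yu [LYY] recently proved the bound $2e^{-cnk}$ for corank at least $k$. Their result covers general entries, including $G(n,p)$. None of these results identifies the exponential rate.

### New results

Fix a non-constant integer-valued random variable $\xi$ with $|\xi|\le K$, where $K$ is an integer. Write $p_a=\mathbb P(\xi=a)$ and
$$\alpha=\max_a p_a,\qquad \beta=\sum_a p_a^2,\qquad H=-\sum_a p_a\log p_a .$$
Then $e^{-H}\le\beta\le\alpha$. By Jensen's inequality, $e^{-H}<\beta$ unless $\xi$ is uniform on its support.

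Let $M_n$ be a symmetric $n\times n$ matrix whose entries above the diagonal are independent copies of $\xi$. Its diagonal entries are arbitrary integers in $[-K,K]$. They may be random, provided that they are independent of the off-diagonal entries.

**Theorem A.** *For every fixed $k\ge1$,*
$$\mathbb P(\operatorname{corank}M_n\ge k)\le(\alpha+o(1))^{kn}.$$
*For a uniformly random symmetric sign matrix, this probability equals $(1/2+o(1))^{kn}$.*

We deduce this from a statement that isolates the short linear dependencies.

**Theorem B.** *For every $\varepsilon>0$ there is $w$ such that, for large $n$,*
$$\mathbb P(M_n\text{ is singular, but every }w\text{ of its columns are linearly independent})\le e^{-(H-\varepsilon)n}.$$

**Theorem C.** *If $\xi$ is not uniform on its support, there is $\beta'<\beta$ such that*
$$\mathbb P(M_n\text{ is singular})=\mathbb P(\text{some two columns are linearly dependent})+O(\beta'^{\,n}).$$
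*For fixed $p\in(0,1)$, the adjacency matrix of $G(n,p)$ is singular with probability*
$$\begin{cases}(1+o(1))\,n(1-p)^{n-1},&p<1/2,\\[2pt] (1/2+o(1))^n,&p=1/2,\\[2pt] (1+o(1))\binom n2(1-p)\big(p^2+(1-p)^2\big)^{n-2},&p>1/2.\end{cases}$$

For sign matrices we do not obtain the conjectured polynomial factor $n^2$.

### The idea

Border a nonsingular symmetric matrix $A$ by a column $x$ and a diagonal entry $d$. The result is singular exactly when $x^TA^{-1}x=d$. Decoupling this quadratic equation loses a constant factor in the exponent.

We use instead the consequence $x^TA^{-1}x\in\mathbb Z$. If $\mathbb Z^n/A\mathbb Z^n$ is cyclic of order $D$, this condition has the form $(u\cdot x)^2\equiv0\pmod D$. It therefore confines $x$ to a *sublattice* of index at least $\sqrt D$.

Our main estimate, Proposition 6, says that a sublattice of index at least $n^{\delta n}$ containing the columns of $A$ contains only $e^{o(n)}$ bounded vectors. It is proved in Sections 3 and 4. Section 5 provides the tools to show that the cokernel is close to having two generators. Section 6 shows that this is enough, and treats small determinants. The theorems are proved in Section 7.

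Several devices are borrowed: following the corank along nested minors [CTV], maximal dissociated sets (as in [TV]), containers [CMMM], random rounding (as in [Liv]), restricting attention to divisors of an already exposed determinant [NW], and the gap $e^{-H}<\beta$ [JSS].

## 2. Preliminaries

We condition on the diagonal, and all upper bounds are uniform in it. Throughout, $n$ is large in terms of the fixed parameters. An event is *negligible* if its probability is $O(e^{-Cn})$ for every fixed $C$. Statements about $M_n$ will also be applied to its principal submatrices on fixed index sets of size $n-o(n)$.

We write $|x|$ for the Euclidean norm and $\mathcal X=\mathbb Z^n\cap[-K,K]^n$. Vectors indexed by a subset of $[n]$ are extended by zeros when needed. Lattices need not have full rank, and $\det\{0\}=1$. Every sublattice of $\mathbb Z^n$ has determinant at least $1$.

Fix two atoms $a<b$ of $\xi$. Put $h=b-a$, $p_0=\min(p_a,p_b)$ and $c_0=-\log(1-p_0)$.

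### Two cited results

**Reverse Minkowski theorem** (Regev and Stephens-Davidowitz [RS]). If every sublattice of a lattice $\Gamma$ of rank $m$ has determinant at least $1$, then $\sum_{y\in\Gamma}e^{-\pi t^2|y|^2}\le3/2$, where $t=10(\log m+2)$.

**Concentration of the spectral measure** (Guionnet and Zeitouni [GZ]). For a fixed convex Lipschitz function $\varphi$ and fixed $t>0$, the variable $n^{-1}\operatorname{tr}\varphi(M_n/\sqrt n)$ differs from its mean by more than $t$ with probability $e^{-\Omega(n^2)}$.

### Simple facts

**(F1)** An affine subspace of dimension $d$ contains at most $(2K+1)^d$ points of $\mathcal X$, since it projects injectively onto some $d$ coordinates.

**(F2)** Call $S\subset\mathbb Z^n$ *$I$-separated* if no two of its points differ by a nonzero vector of $\{0,\pm h\}^I$. If $x$ has independent coordinates, and those in $I$ are copies of $\xi$, then $\mathbb P(x\in S)\le e^{-c_0|I|}$.

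Indeed, the law of $\xi$ is a mixture in which the uniform law on $\{a,b\}$ has weight $2p_0$. Condition on the set $I'\subset I$ of coordinates drawn from this component, and on all other coordinates. The conditional probability is at most $2^{-|I'|}$, whose mean is $(1-p_0)^{|I|}$.

**(F3)** Call a prime *large* if it exceeds $\sqrt n$, and an integer *smooth* if it has no large prime factor. A positive integer $q\le n^n$ has at most $(n^2)^{\sqrt n}\le \exp(n^{2/3})$ smooth divisors. It has at most $2n$ large prime factors, counted with multiplicity.

**(F4)** For fixed $\delta>0$, the event that $M_n$ has more than $\delta n$ eigenvalues in $[-n^{1/4},n^{1/4}]$ is negligible.

Indeed, $M_n$ is the sum of a centered Wigner matrix, a matrix of rank at most one and a bounded diagonal matrix. By Wigner's theorem, the expected spectral measure of $M_n/\sqrt n$ tends to a semicircle law. Now apply [GZ] to a narrow tent function at $0$, which is a difference of convex Lipschitz functions.

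### Invariant factors

For an $n\times n$ integer matrix $A$, write
$$\operatorname{coker}A=\mathbb Z^n/A\mathbb Z^n\cong\bigoplus_{j=1}^n\mathbb Z/d_j(A),\qquad d_j\ge0,\quad d_{j+1}\mid d_j .$$
Thus the zeros come first, followed by the nonzero factors in decreasing order. If the entries lie in $[-K,K]$, every nonzero $d_j$ is at most $n^n$, by Hadamard's inequality. Put
$$D_j(A)=\prod_{i>j}d_i(A),\qquad \kappa_q(A)=|\ker(A\bmod q)|=\prod_i\gcd(d_i(A),q).$$

**(F5)** We have $q\mid d_j(A)$ if and only if $\operatorname{coker}A$ surjects onto $(\mathbb Z/q)^j$. If an abelian group surjects onto $(\mathbb Z/q)^j$, then its quotient by any cyclic subgroup surjects onto $(\mathbb Z/q)^{j-1}$.

Set $\ell=\lceil n^{2/3}\rceil$.

**Lemma 1.** *Outside a negligible event, $d_\ell(M_n)$ divides $h$. In that case $\operatorname{corank}M_n<\ell$, $D_j(M_n)\le h^n$ for $j\ge\ell$, and $\kappa_q(M_n)\le q^\ell h^n$ for all $q\ge1$.*

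*Proof.* Otherwise there is a prime power $q\le n^n$ with $q\mid d_\ell$ and $q\nmid h$. The kernel modulo $q$ then contains $\ell$ vectors that form an identity matrix on some $\ell$ coordinates. Put these coordinates last, and write $M_n=\begin{pmatrix}A&X\\X^T&D\end{pmatrix}$. For some matrix $W$,
$$AW\equiv-X,\qquad D\equiv-X^TW\pmod q.$$
If $W'$ is any solution of $AW'\equiv-X$, then $X^TW'\equiv-W^TAW'\equiv W^TX$, which does not depend on $W'$. Hence $A$ and $X$ determine $D$ modulo $q$. Since $a\not\equiv b\pmod q$, the total probability is at most $n^n2^n(1-p_0)^{\binom\ell2}$. ∎

## 3. Few subspaces have small height

**Lemma 2.** *Let $\Gamma$ be a lattice of rank at most $2n$, and let $\rho,\tau>0$. There is a sublattice $L$ with $\det L\le\tau^{\operatorname{rank}L}$ such that the points of $\Gamma$ of norm at most $\rho$ lie in at most*
$$2\exp\big(C(\rho\log n/\tau)^2\big)$$
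*cosets of $L$. Here $C$ is absolute. If $\tau<1$ and every sublattice of $\Gamma$ has determinant at least $1/D$, then $\operatorname{rank}L\le\log D/\log(1/\tau)$.*

*Proof.* Choose $L$ to minimize $\det L/\tau^{\operatorname{rank}L}$. The minimum exists because only finitely many sublattices have determinant below a given bound. It is at most $1$, and $L=\Gamma\cap\operatorname{span}L$.

Identify $\Gamma/L$ with the orthogonal projection of $\Gamma$ onto $L^\perp$. By minimality, each of its sublattices of rank $i$ has determinant at least $\tau^i$. Apply the reverse Minkowski theorem to $\tau^{-1}(\Gamma/L)$. The last assertion follows from $1/D\le\tau^{\operatorname{rank}L}$. ∎

Set $\Delta=(\log n)^{4n}$.

**Lemma 3.** *The rational $n\times n$ matrices $B$ with $\|B\|\le1$ and $[\mathbb Z^n+B\mathbb Z^n:\mathbb Z^n]\le\Delta$ can be partitioned into $e^{o(n^2)}$ classes so that, uniformly, $\operatorname{rank}(B-B')=o(n)$ for $B,B'$ in the same class.*

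*Proof.* We attach a record to each $B$, and partition by the record. Auxiliary choices, such as the sublattices given by Lemma 2, are made as functions of the data already recorded. Let $Q=\lceil\exp\sqrt{\log n}\,\rceil$, and let $b_1,\dots,b_n$ be the columns of $B$.

*Step 1: a few columns control the denominators.* Choose a maximal $J\subset[n]$ such that $B_Jc\notin\mathbb Z^n$ for every nonzero integer vector $c\in[-Q,Q]^J$. Here $B_J$ consists of the columns indexed by $J$. Let $m=|J|$. The vectors $B_Jc$ with $c\in\{1,\dots,Q\}^J$ are distinct modulo $\mathbb Z^n$, so $Q^m\le\Delta$. Hence
$$m=o(n),\qquad (m+1)\log\Delta=o(n^2).$$
For each $j$ we can write
$$q_jb_j=z_j+B_Jc_j,\tag{1}$$
with an integer $1\le q_j\le Q$ and integer vectors $z_j\in\mathbb Z^n$, $c_j\in[-Q,Q]^J$. This is trivial for $j\in J$, and follows from maximality otherwise. Record $J$ and all the $q_j$.

*Step 2: approximate $B_J$.* The rows of $B_J$ have norm at most $1$ and lie in $\Gamma=\mathbb Z^J+B_J^T\mathbb Z^n$. The Smith normal form of the rational matrix $B_J$ shows that
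$$[\Gamma:\mathbb Z^J]=[\mathbb Z^n+B_J\mathbb Z^J:\mathbb Z^n]\le\Delta .$$
There are at most $N^m$ superlattices of $\mathbb Z^m$ of index $N$, since each is reached by steps of prime index $p$ with at most $p^m$ choices. So $\Gamma$ has at most $\Delta^{m+1}=e^{o(n^2)}$ possible values. Record it.

Every sublattice of $\Gamma$ has determinant at least $1/\Delta$. Apply Lemma 2 with $\rho=1$ and $\tau=n^{-1/4}$, and let $U$ be the span of the resulting sublattice. Then $u=\dim U\le4\log\Delta/\log n$, so $u\log Q=o(n)$. The projection of each row of $B_J$ onto $U^\perp$ has $e^{o(n)}$ possible values.

Fix an orthonormal basis of $U$, and put $\eta=1/(Q^2\sqrt n)$. In every row of $B_J$, round each of the $u$ coordinates in this basis to an adjacent multiple of $\eta$, independently and without bias. Leave the component in $U^\perp$ unchanged. The resulting matrix $\widetilde B$ satisfies
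$$\mathbb E|(\widetilde B-B_J)c_j|^2\le n\eta^2|c_j|^2\le n/Q^2 .$$
So for some rounding,
$$|(\widetilde B-B_J)c_j|^2\le n/Q\tag{2}$$
holds for all but at most $n/Q$ indices $j$. Call the indices satisfying (2) *good*. Record $\widetilde B$ and the set of good indices.

The $U$-component of a row of $\widetilde B$ is $\eta y$, where $y\in\mathbb Z^u$ and $|y|\le2Q^2\sqrt n$. The number of such $y$ is at most
$$e^{4n/Q}\Big(\sum_{i\in\mathbb Z}e^{-i^2/Q^5}\Big)^u\le e^{4n/Q}Q^{3u}=e^{o(n)}.$$
Thus $\widetilde B$ has $e^{o(n^2)}$ possible values.

*Step 3: the remaining columns.* Consider the lattice
$$\Gamma'=\{(z+\widetilde Bc,\ c/Q^2):z\in\mathbb Z^n,\ c\in\mathbb Z^J\}.$$
Project any of its sublattices onto the second factor. The kernel is a sublattice of $\mathbb Z^n$, and the image is a sublattice of $Q^{-2}\mathbb Z^J$. Its determinant is at least the product of their determinants, hence at least $Q^{-2m}$.

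For good $j$, (1) and (2) show that the point of $\Gamma'$ given by $(z_j,c_j)$ has norm at most
$$Q+\sqrt{n/Q}+\sqrt n/Q\le3\sqrt{n/Q}.$$
Apply Lemma 2 with this radius and $\tau=Q^{-1/4}$. It gives a sublattice of rank at most $8m$, and $\exp(O(n\log^2n/\sqrt Q))=e^{o(n)}$ possible cosets. Record the coset for each good $j$.

There are $e^{o(n^2)}$ records in all. Suppose that $B$ and $B'$ have the same record. For good $j$, the vectors $z_j-z_j'$ lie in one subspace of dimension at most $8m$. By (1), $\operatorname{rank}(B-B')\le10m+n/Q=o(n)$. ∎

Let $\mathcal V$ be the set of rational subspaces $V\subset\mathbb R^n$ with $\det(V\cap\mathbb Z^n)\le\sqrt\Delta$.

**Corollary 4.** *There is a family $\mathcal F\subset\mathcal V$ of size $e^{o(n^2)}$ such that for every $V\in\mathcal V$ some $V_0\in\mathcal F$ satisfies*
$$\dim(V+V_0)\le\min(\dim V,\dim V_0)+o(n).$$

*Proof.* Let $P_V$ be the orthogonal projection onto $V$, and let $L=V\cap\mathbb Z^n$. Then $P_V\mathbb Z^n$ lies in the dual lattice $L^*$, and $[L^*:L]=(\det L)^2\le\Delta$. So Lemma 3 applies to $P_V$. Choose one such projection from each class that contains one. Modulo either $V$ or $V_0$, the space $V+V_0$ is spanned by the range of $P_V-P_{V_0}$. ∎

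## 4. Lattices containing the columns

Call a lattice $\Lambda$ *admissible for $A$* if $A\mathbb Z^n\subset\Lambda\subset\mathbb Z^n$ and $\Lambda\cap\mathcal X$ spans $\mathbb R^n$. Its index in $\mathbb Z^n$ is then at most $n^n$. If $A$ is nonsingular with entries in $[-K,K]$, the spanning condition is automatic.

**Lemma 5.** *Let $\Lambda\subset\mathbb Z^n$ be a lattice such that $\Lambda\cap\mathcal X$ spans $\mathbb R^n$. Let $G=\mathbb Z^n/\Lambda$, and let $L\subset\Lambda$ be a sublattice. Let $q\ge1$ be an integer and $Y\ge q\sqrt n$. Let $\Pi=-\Pi\subset\mathbb Z^n$ contain $0$ and consist of vectors of norm at most $Y$. Suppose that $\operatorname{span}\Pi$ has dimension at most $s$ modulo $\operatorname{span}L$. Then there is $I\subset[n]$ such that*
$$qy\notin\Lambda+\Pi\ \text{ for all nonzero }y\in\{0,\pm1\}^I,\qquad |qG|\le\det L\cdot(2KnY)^{|I|+s}.$$

*Proof.* Take $I$ maximal with the first property. Then for each standard basis vector $e_i$ there is $w_i\in q\{0,\pm1\}^I+\Pi$ with $qe_i\equiv w_i\pmod\Lambda$. Note that $|w_i|\le2Y$.

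Let $W$ be the matrix with columns $w_i$. Then $Wx\equiv qx\pmod\Lambda$ for all $x\in\mathbb Z^n$. So $W\mathbb Z^n+L$ maps onto $qG$, with kernel containing $W\Lambda+L$. These two lattices have the same span, and therefore
$$|qG|\le\frac{\det(W\Lambda+L)}{\det(W\mathbb Z^n+L)}\le\det(W\Lambda+L).$$
Their common span is generated by $L$ and at most $|I|+s$ vectors $Wx$ with $x\in\Lambda\cap\mathcal X$. Each such vector has norm at most $2KnY$. Hadamard's inequality finishes the proof. ∎

Take $L=\Pi=\{0\}$, $q=h$ and $Y=h\sqrt n$. Then $\Lambda$ is $I$-separated and $|hG|\le n^{2|I|}$. By (F2), a vector $x$ of independent copies of $\xi$ satisfies
$$\mathbb P(x\in\Lambda)\le|hG|^{-c_0/(2\log n)}.\tag{3}$$
This bound holds for every admissible lattice. When $A$ is random, much more is true.

**Proposition 6.** *Fix $\varepsilon,\delta>0$. Outside a negligible event, every lattice $\Lambda$ that is admissible for $A=M_n$ and has index at least $n^{\delta n}$ satisfies $|\Lambda\cap\mathcal X|\le e^{\varepsilon n}$.*

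*Proof.* We may assume $\varepsilon<1$. Set
$$\gamma=\frac{\varepsilon}{4\log(2K+1)},\quad C_0=\lceil12/\gamma\rceil,\quad R=n^{C_0},\quad Y=Rn^2,\quad\lambda=\frac\delta{C_0+5}.$$
Suppose that $A$ satisfies the conclusion of Lemma 1 and that $\Lambda$ is a counterexample. Put $G=\mathbb Z^n/\Lambda$. Steps 1–3 derive a consequence that does not mention $\Lambda$. Step 4 bounds its probability.

*Step 1: a subspace from $\mathcal F$.* Apply Lemma 2 to $\Lambda$ with $\rho=K\sqrt n$ and $\tau=\log^2n$. We obtain $L\subset\Lambda$ with $\det L\le\sqrt\Delta$ such that $e^{o(n)}$ cosets of $L$ cover $\Lambda\cap\mathcal X$. One coset contains at least $e^{\varepsilon n/2}$ points of $\mathcal X$. By (F1), $\operatorname{rank}L\ge2\gamma n$.

Since $\operatorname{span}L\in\mathcal V$, Corollary 4 gives $V_0\in\mathcal F$ with $\dim V_0\ge\gamma n$ whose dimension modulo $\operatorname{span}L$ is $o(n)$. Put
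$$\Pi=\{y\in V_0\cap\mathbb Z^n:|y|\le Y\}.$$

*Step 2: a set of coordinates.* For each integer $1\le q\le R$, Lemma 1 gives
$$|hqG|=\frac{|G|}{|G/hqG|}\ge\frac{n^{\delta n}}{\kappa_{hq}(A)}\ge n^{\delta n-o(n)}.$$
Apply Lemma 5 with multiplier $hq$. Since $2KnY\le n^{C_0+4}$ and $\det L\le n^{o(n)}$, we obtain a set $I_q$ with $|I_q|\ge\lambda n$ and
$$hqy\notin\Lambda+\Pi\quad\text{for all nonzero }y\in\{0,\pm1\}^{I_q}.\tag{4}$$
There is a set $I$ with $|I|\le\gamma n/2$ and $|I\cap I_q|\ge\lambda\gamma n/8$ for all $q\le R$. Indeed, a random set of density $\gamma/4$ works by Chernoff's bound, since $R$ is polynomial in $n$.

*Step 3: many short relations.* Choose a maximal $N\subset[n]\setminus I$ such that $Ac\notin V_0$ for all nonzero integer vectors $c\in[-R,R]^N$. The vectors $Ac$ with $c\in\{1,\dots,R\}^N$ have distinct projections onto $V_0^\perp$, of norm at most $RKn^{3/2}$.

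The projection of $\mathbb Z^n$ onto $V_0^\perp$ is a lattice of rank at most $(1-\gamma)n$. Its determinant is $1/\det(V_0\cap\mathbb Z^n)\ge\Delta^{-1/2}$. It is generated by vectors of norm at most $1$, so its Voronoi cell lies in the ball of radius $n$. Comparing volumes gives
$$R^{|N|}\le\sqrt\Delta\,(Rn^2)^{(1-\gamma)n}\le R^{(1-\gamma)n}n^{3n}\le R^{(1-3\gamma/4)n}.$$
Hence $J=[n]\setminus(I\cup N)$ has at least $\gamma n/4$ elements. Define
$$S=\{Ac+y:\ c\in(\mathbb Z\cap[-R,R])^N,\ y\in V_0\cap\mathbb Z^n,\ |y|\le Y/2\},$$
and let $S_q=\{x\in\mathbb Z^n:qx\in S\}$.

By maximality of $N$, and since $RKn^{3/2}\le Y/2$, each column $Ae_j$ with $j\in J$ belongs to $S_q$ for some $1\le q\le R$. Also $S-S\subset\Lambda+\Pi$. So by (4), every $S_q$ is $(I\cap I_q)$-separated.

Let $\Omega$ be the union of those $S_q$, $1\le q\le R$, that are $I'$-separated for some $I'\subset I$ with $|I'|\ge\lambda\gamma n/8$. We have shown that
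$$Ae_j\in\Omega\quad\text{for all }j\in J.\tag{5}$$
The definition of $\Omega$ involves only $V_0$, $I$, $N$ and the columns of $A$ indexed by $N$.

*Step 4: the union bound.* Fix $V_0\in\mathcal F$ and a partition $[n]=I\sqcup N\sqcup J$ with $|J|\ge\gamma n/4$. Condition on all entries outside the blocks $I\times J$ and $J\times I$. This determines $\Omega$. The columns $Ae_j$, $j\in J$, are now independent, and their coordinates in $I$ are independent copies of $\xi$. By (F2), the probability of (5) is at most
$$\big(Re^{-c_0\lambda\gamma n/8}\big)^{\gamma n/4}\le e^{-cn^2}$$
for some fixed $c>0$. There are only $3^n|\mathcal F|=e^{o(n^2)}$ choices of $V_0$ and the partition. ∎

**Corollary 7.** *Fix $\varepsilon,\delta>0$. Outside a negligible event, the following holds for every $q\ge1$ and every surjective homomorphism $\chi:\mathbb Z^n\to\mathbb Z/q$ whose kernel is admissible for $M_n$:*
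$$\#\{x\in\mathcal X:\gcd(\chi(x),q)>n^{\delta n}\}\le e^{\varepsilon n}.$$

*Proof.* We have $q\le n^n$. Choose $\eta\in(0,1)$ so small that $\sum_{i\le\lceil\eta n\rceil}\binom{2n}i\le e^{\varepsilon n/3}$. Let $\mathcal D$ consist of the divisors of $q$ that are at least $n^{\eta\delta n/4}$ and are either smooth or products of at most $\lceil\eta n\rceil$ large primes. By (F3), $|\mathcal D|\le e^{\varepsilon n/2}$.

Every divisor $g>n^{\delta n}$ of $q$ is a multiple of a member of $\mathcal D$. If its smooth part is at least $n^{\delta n/2}$, take that part. Otherwise take the product of its $\lceil\eta n\rceil$ greatest large prime factors, counted with multiplicity, or of all of them if there are fewer.

For $f\in\mathcal D$, the lattice $\{x:f\mid\chi(x)\}$ is admissible and has index $f$. Apply Proposition 6 with parameters $\varepsilon/2$ and $\eta\delta/4$, and sum over $\mathcal D$. ∎

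## 5. How the cokernel changes under bordering

**Lemma 8.** *Let $A$ be a symmetric integer $n\times n$ matrix with entries in $[-K,K]$ and corank at most $1$. Let $2\le j<n$ and $q=d_j(A)$. There is a surjective homomorphism $\chi:\mathbb Z^n\to(\mathbb Z/q)^{j-1}$, with kernel admissible for $A$, such that every integer matrix $A^+=\begin{pmatrix}A&x\\x^T&d\end{pmatrix}$ satisfies*
$$D_j(A^+)\le g(x)^2D_{j+1}(A).$$
*Here $g(x)$ is the greatest common divisor of $q$ and the coordinates of $\chi(x)$.*

*Proof.* Note that $q\ne0$. Choose $i$ so that $A\mathbb Z^n+\mathbb Ze_i$ has full rank. By (F5) there is a surjection $\chi$ vanishing on this lattice. Its kernel is admissible.

Write $\{u\cdot x:u\in\ker(A\bmod q)\}=f\mathbb Z/q\mathbb Z$, where $f\mid q$. Each coordinate of $\chi$ is given by such a vector $u$, so $f\le g(x)$.

Suppose that $(v,t)\in\ker(A^+\bmod q)$. Then $Av+tx\equiv0$. Pairing with $\ker(A\bmod q)$ gives $tf\equiv0$, so $t$ has at most $f$ possible values. The solutions with $t=0$ are the $v\in\ker(A\bmod q)$ with $v\cdot x\equiv0$, and there are $\kappa_q(A)f/q$ of them. Therefore
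$$\kappa_q(A^+)\le f^2\kappa_q(A)/q=f^2q^{j-1}d_{j+1}(A)D_{j+1}(A).\tag{6}$$

The group $\mathbb Z^n/(A\mathbb Z^n+\mathbb Zx)$ is a quotient by a cyclic subgroup of both $\operatorname{coker}A$ and $\operatorname{coker}A^+$. By (F5),
$$d_{i+1}(A)\mid d_i(A^+),\qquad d_{i+1}(A^+)\mid d_i(A).$$
Thus $\gcd(d_i(A^+),q)$ equals $q$ for $i<j$, is at least $d_{j+1}(A)$ for $i=j$, and equals $d_i(A^+)$ for $i>j$. Hence
$$\kappa_q(A^+)\ge q^{j-1}d_{j+1}(A)D_j(A^+).$$
Compare this with (6). ∎

We will use two standard facts about deleting an index, that is, a row and the corresponding column, from a symmetric matrix. If the matrix is nonsingular, the result has corank at most $1$. If the index is in the support of a kernel vector, the rank is unchanged, so the corank drops by $1$.

**Proposition 9.** *For all $\delta,C_1>0$ there is $r\ge3$ such that*
$$\mathbb P\big(\operatorname{corank}M_n\le1,\ D_r(M_n)>n^{\delta n}\big)\le e^{-C_1n}.$$

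*Proof.* Suppose that $\operatorname{corank}M_n\le1$. Deleting suitable indices one at a time gives a chain
$$M_n=A_r\supset A_{r+1}\supset\dots\supset A_\ell$$
of principal submatrices, all of corank at most $1$. There are at most $n^\ell=e^{o(n)}$ lists of deleted indices, so it suffices to treat a fixed list.

For $r\le j<\ell$, apply Lemma 8 with index $j$ to $A=A_{j+1}$ and $A^+=A_j$. Let $g_j$ be the resulting value of $g$. Put $g_j=1$ if $\operatorname{corank}A_{j+1}>1$. Outside the negligible event of Lemma 1 for $A_\ell$, if all the coranks are at most $1$, then
$$D_r(M_n)\le h^n\prod_{j=r}^{\ell-1}g_j^2.\tag{7}$$

Condition on $A_{j+1}$, of corank at most $1$, and let $f\mid q=d_j(A_{j+1})$. The event $f\mid g_j$ puts the new column in an admissible lattice with quotient $(\mathbb Z/f)^{j-1}$. By (3), with $c=c_0/8$,
$$\mathbb P(f\text{ divides }g_j\mid A_{j+1})\le\min(1,h/f)^{2cj/\log n}.$$
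Put $\theta=cr/\log n\le1$ and $\sigma_j=\min(2,cj/\log n)$. Since $\theta+\sigma_j\le2cj/\log n$,
$$\mathbb E[g_j^\theta\mid A_{j+1}]\le h^3\sum_{f\mid q}f^{-\sigma_j}.$$
If $\sigma_j=2$, the sum is at most $2$. There are $O(\log n)$ other indices $j$. For each of them, (F3) bounds the sum by $\exp(n^{2/3})(1+e^{-cj/2})^{2n}$.

Expose the chain from its smallest matrix to its largest. For large enough $r$ we obtain
$$\mathbb E\prod_jg_j^\theta\le\exp\Big(o(n)+2n\sum_{j\ge r}e^{-cj/2}\Big)\le e^n.$$
By Markov's inequality,
$$\mathbb P\Big(\prod_jg_j>n^{\delta n/3}\Big)\le\exp(n-cr\delta n/3).$$
Take $r$ large and use (7). ∎

## 6. Few columns make the bordered matrix singular

**Lemma 10.** *For every $\varepsilon>0$ there is $\delta_0>0$ such that the following holds outside a negligible event. If $A=M_n$ satisfies $0<|\det A|\le n^{\delta_0n}$, then*
$$\#\{x\in\mathcal X:|A^{-1}x|\le n^2\}\le e^{\varepsilon n}.$$

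*Proof.* Let $\delta_0=\varepsilon/(48\log(2K+1))$. Let $U$ be the span of the eigenvectors of $A$ with eigenvalues in $[-n^{1/4},n^{1/4}]$. By (F4) we may assume that $\dim U\le\delta_0n$. Let $\Phi$ be the linear map that multiplies $U$ by $n^{-2}$ and fixes $U^\perp$ pointwise.

The lattice $A^{-1}\mathbb Z^n$ contains $\mathbb Z^n$ with index $|\det A|$. So every sublattice of $\Gamma=\Phi A^{-1}\mathbb Z^n$ has determinant at least $n^{-3\delta_0n}$. Each vector $x$ being counted satisfies $|\Phi A^{-1}x|\le1+Kn^{1/4}$.

Apply Lemma 2 to $\Gamma$ with this radius and $\tau=n^{-1/8}$. It follows that the vectors $x$ lie in $e^{o(n)}$ affine subspaces of dimension at most $24\delta_0n$. Now use (F1). ∎

**Proposition 11.** *For every $\varepsilon>0$ there is $\delta>0$ such that the following holds outside a negligible event. If $A=M_n$ is nonsingular and $D_2(A)\le n^{\delta n}$, then the set*
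$$T(A)=\{x\in\mathcal X:\ x^TA^{-1}x\in\mathbb Z,\ |A^{-1}x|\le n^2\}$$
*has at most $2e^{\varepsilon n}$ elements.*

*Proof.* Take $\delta_0$ from Lemma 10, and put $\delta=\delta_0/20$ and $E=n^{\delta n}$. Assume the conclusions of Lemma 10 and Corollary 7. We may suppose that $|\det A|>E^{20}$. Since $|\det A|\le d_1^2D_2$ and $d_3\le D_2\le E$, the integer $N=d_1/d_3$ satisfies $N\ge E^8$.

The matrix $F=d_1A^{-1}$ is symmetric and integral. Its Smith normal form has diagonal entries $d_1/d_i$. The first is $1$, and all but the first two are divisible by $N$. So $Fv_0$ is primitive for some $v_0\in\mathbb Z^n$, and $F$ is congruent modulo $N$ to an integer matrix of rank at most $2$.

Write $[x,y]=x^TFy$. The Gram determinant of any three integer vectors for this form vanishes modulo $N$. For $x\in T(A)$ we also have $[x,x]\equiv0\pmod N$. Expanding the determinant gives
$$2[x,y][y,z][x,z]\equiv0\pmod N\qquad\text{for all }x,y,z\in T(A).\tag{8}$$

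For $v\in\mathbb Z^n$, let $\nu(v)$ be the greatest common divisor of $N$ and the entries of $Fv$. The map $x\mapsto[v,x]/\nu(v)$ is a surjection onto $\mathbb Z/(N/\nu(v))$. It vanishes on $A\mathbb Z^n$ because $FA=d_1I$. By Corollary 7, for each $v$, all but at most $e^{\varepsilon n}$ vectors $x\in\mathcal X$ satisfy
$$\gcd([v,x],N)\le\nu(v)E.\tag{9}$$
Note that $\nu(v_0)=1$ and $\nu(x)\le\gcd([v_0,x],N)$.

Suppose that $|T(A)|>2e^{\varepsilon n}$. Choose successively:

- $x\in T(A)$ satisfying (9) for $v=v_0$;
- $y\in T(A)$ satisfying (9) for $v=v_0$ and $v=x$;
- $z\in T(A)$ satisfying (9) for $v=x$ and $v=y$.

Then $\nu(x),\nu(y)\le E$. So each of the three pairings in (8) has greatest common divisor at most $E^2$ with $N$. Hence $N\le2E^6$, a contradiction. ∎

## 7. Proofs of the theorems

### Proof of Theorem B

For a vector $x$ with entries in the support of $\xi$, put $\iota(x)=-\sum_i\log p_{x_i}$. A vector of independent copies of $\xi$ equals $x$ with probability $e^{-\iota(x)}$. Call an index *atypical* if the off-diagonal part $x$ of its column has $\iota(x)<(H-\varepsilon)n$. For sign matrices there are no atypical indices.

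Fix a set of $w_0$ indices, where $w_0$ is a constant. The entries of their columns outside the corresponding principal block are independent. By Hoeffding's inequality, all these indices are atypical with probability at most $e^{-cw_0n}$, where $c=c(\xi,\varepsilon)>0$. So we can choose $w_0$ such that there are fewer than $w_0$ atypical indices with probability at least $1-e^{-Hn}$. Put $w=2w_0$.

Take $\delta$ from Proposition 11. Take $r$ from Proposition 9 with parameters $\delta/4$ and $C_1=2H$.

Suppose that $M=M_n$ is singular and that every $w$ of its columns are independent. By Lemma 1 and the above, we may assume that its corank is less than $\ell$ and that it has fewer than $w_0$ atypical indices.

*Step 1: a protected set of indices.* There is a set $W$, containing the atypical indices, such that $|W|\le w$ and the principal submatrix $M[W]$ is nonsingular. We regard the empty matrix as nonsingular.

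To find $W$, start with the atypical indices. If $M[W]v=0$ with $v\ne0$, independence of the columns gives $i\notin W$ with $(Mv)_i\ne0$. The restriction of column $i$ to $W$ is then outside the range of $M[W]$. So adding $i$ to $W$ raises the rank by $2$ and lowers the corank by $1$. The process stops in fewer than $w_0$ steps.

*Step 2: a chain of minors.* Delete indices outside $W$ one at a time, as follows.

- If the current matrix is singular, take a nonzero kernel vector $v$ and delete an index $i\notin W$ maximizing $|v_i|$. This $v_i$ is nonzero because $M[W]$ is nonsingular.
- If the current matrix is nonsingular, delete any index outside $W$.

Let $A_2$ be the first nonsingular matrix reached, and let $A_1$ be its predecessor. Continue until we have a chain $A_1\supset A_2\supset\dots\supset A_r$. All these matrices have corank at most $1$, and at most $\ell+r$ indices have been deleted. Let $m$ be the size of $A_2$. Let $x_j$ be the column that borders $A_{j+1}$ in $A_j$.

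Each $x_j$ is obtained from the column of a typical index by removing $o(n)$ entries. Hence
$$\iota(x_j)\ge(H-2\varepsilon)n.\tag{10}$$

The kernel of $A_1$ is spanned by $(y,-1)$, where $y=A_2^{-1}x_1$. So $x_1^Ty$ is a diagonal entry of $M$, and in particular an integer. The deletion rule gives $|y_i|\le1$ for $i\notin W$. The entries of $M[W]^{-1}$ are bounded in terms of $w$ and $K$. So the rows indexed by $W$ in the equation $A_2y=x_1$ give $|y_i|=O(n)$ for $i\in W$. Thus $|y|\le m^2$, and
$$x_1\in T(A_2).\tag{11}$$

*Step 3: the probability of such a chain.* There are $e^{o(n)}$ possible lists of deleted indices. Fix one. Each $x_j$ is now a vector of independent copies of $\xi$, independent of $A_{j+1}$. We bound the probability that the chain has the properties found in Step 2.

Discard the exceptional events of Proposition 9 for $A_r$, of Proposition 11 for $A_2$, and of Corollary 7 for $A_3,\dots,A_r$, the last with parameters $\varepsilon$ and $\delta/(8r)$. Their total probability is at most $e^{-Hn}$.

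For $2\le j<r$, let $g_j(\cdot)$ be the function given by Lemma 8 for $A_{j+1}$ and index $j$. Let $T_j$ be the set of integer vectors $x$ with entries in $[-K,K]$ and $g_j(x)>m^{\delta m/(8r)}$. Corollary 7, applied to the first coordinate of $\chi$, gives $|T_j|\le e^{\varepsilon n}$.

If $x_j\notin T_j$ for all $2\le j<r$, then Lemma 8 gives
$$D_2(A_2)\le D_r(A_r)\prod_{j=2}^{r-1}g_j(x_j)^2\le m^{\delta m/2}.$$
In that case $|T(A_2)|\le2e^{\varepsilon n}$ by Proposition 11.

In view of (11), in every case some $x_j$, $1\le j<r$, lies in a set that is determined by $A_{j+1}$ and has at most $2e^{\varepsilon n}$ elements. The probability that this happens together with (10) is at most $2re^{\varepsilon n}e^{-(H-2\varepsilon)n}$.

Summing over the lists and adding the discarded events gives the bound $e^{-(H-4\varepsilon)n}$. Replace $\varepsilon$ by $\varepsilon/4$. ∎

### Short dependencies

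Suppose that some $w$ columns of $M_n$ are dependent, where $w$ is fixed. Take a minimal dependent set, of size $s\le w$. By Cramer's rule it satisfies a relation whose coefficients $v_1,\dots,v_s$ are nonzero integers bounded in terms of $w$ and $K$. There are $O(n^w)$ choices for the set and the relation. Using the rows outside the set, each choice has probability at most
$$\mathbb P(v_1\xi_1+\dots+v_s\xi_s=0)^{n-s}\le\alpha^{n-s},\tag{12}$$
where the $\xi_i$ are independent copies of $\xi$.

### Proof of Theorem A

The upper bound for $k=1$ follows from Theorem B, (12) and $e^{-H}\le\alpha$.

Let $k\ge2$ and fix $\varepsilon>0$. By Lemma 1 we may assume that the rank $m$ of $M_n$ satisfies $n-\ell<m\le n-k$. Choose a principal $m\times m$ submatrix $A$ with $|\det A|$ maximal. It is nonsingular, and after reordering the indices,
$$M_n=(I\ \ A^{-1}X)^T\,A\,(I\ \ A^{-1}X),$$
where $X$ is the block bordering $A$. Let $x_1,\dots,x_k$ be the first $k$ columns of $X$. Then $x_i^TA^{-1}x_j\in\mathbb Z$ for all $i,j$. Exchanging the $s$-th index of $A$ for the index of $x_i$ multiplies the determinant by $(A^{-1}x_i)_s^2$. By maximality, every entry of $A^{-1}x_i$ has absolute value at most $1$.

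At a cost of a factor $e^{o(n)}$, fix the index set of $A$. Then $A,x_1,\dots,x_k$ are independent, and each $x_i$ takes any given value with probability at most $\alpha^m$. Take $\delta_0$ from Lemma 10. We ignore negligible events below.

If $|\det A|\le m^{\delta_0m}$, Lemma 10 bounds the conditional probability by $(e^\varepsilon\alpha)^{km}$.

Otherwise, apply Proposition 9 with parameters $\delta_0/2$ and $C_1=k\log(1/\alpha)$. Outside an event of probability $\alpha^{km}$, we have
$$d_1(A)^r\ge|\det A|/D_r(A)\ge m^{\delta_0m/2}.$$
So $d_1(A)\ge m^{2\delta m}$, where $\delta=\delta_0/(4r)$. There are two cases.

- *Every $x_i$ has order less than $m^{\delta m}$ in $\operatorname{coker}A$.* Fix a surjection $\chi:\operatorname{coker}A\to\mathbb Z/d_1$. Then $\gcd(\chi(x_i),d_1)>m^{\delta m}$ for all $i$. By Corollary 7 this has probability at most $(e^\varepsilon\alpha)^{km}$.

- *Some $x_i$, say $x_1$, has order at least $m^{\delta m}$.* The matrix obtained by bordering $A$ with $x_1$ is singular. By the case $k=1$, this has probability at most $(\alpha+o(1))^m$. The other $k-1$ columns lie in the lattice $\{y\in\mathbb Z^m:x_1^TA^{-1}y\in\mathbb Z\}$. This lattice is admissible for $A$, and its index is the order of $x_1$. By Proposition 6, the conditional probability given $A$ and $x_1$ is at most $(e^\varepsilon\alpha)^{(k-1)m}$.

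Since $\varepsilon$ is arbitrary and $m=n-o(n)$, the upper bound follows.

For a uniformly random symmetric sign matrix, the first $k+1$ columns coincide with probability at least $c_k2^{-kn}$, where $c_k>0$. This gives the matching lower bound. ∎

### Proof of Theorem C

Consider (12) with $s\ge3$. By Cauchy–Schwarz, $\mathbb P(v_1\xi_1+v_2\xi_2=t)\le\beta$ for every $t$. Equality forces $v_1\xi$ and $t-v_2\xi$ to have the same law. Comparing means, this can happen for at most one $t$. The sum $v_3\xi_3+\dots+v_s\xi_s$ is non-constant, so
$$\mathbb P(v_1\xi_1+\dots+v_s\xi_s=0)<\beta.$$

If $\xi$ is not uniform, choose $\varepsilon$ with $e^{-(H-\varepsilon)}<\beta$, and take $w$ from Theorem B. Only finitely many coefficient vectors occur in (12). So minimal dependent sets of sizes $3,\dots,w$ contribute $O(\beta'^{\,n})$ for some $\beta'<\beta$. Together with Theorem B, this proves the first assertion.

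For $G(n,p)$ we have $\beta=p^2+(1-p)^2$. Some two columns are dependent exactly when there is an isolated vertex, or a pair of non-adjacent vertices with the same neighborhood. The expected numbers of these configurations are
$$n(1-p)^{n-1}\qquad\text{and}\qquad\binom n2(1-p)\beta^{n-2}.$$
Two given vertices are both isolated with probability $(1-p)^{2n-3}$. Two given distinct pairs both have equal neighborhoods with probability $O\big(\beta^{2n}+(p^3+(1-p)^3)^n\big)$. By Bonferroni's inequalities, the probability that each type of configuration occurs is asymptotic to its expected number.

Finally, $\beta<1-p$ when $p<1/2$, and $\beta>1-p$ when $p>1/2$. This gives the two asymptotic formulas. For $p=1/2$, the upper bound is Theorem A, and an isolated vertex gives the lower bound. ∎

## References

[CJMS1] M. Campos, M. Jenssen, M. Michelen, J. Sahasrabudhe, *Singularity of random symmetric matrices revisited*, Proc. Amer. Math. Soc. 150 (2022).

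[CJMS2] M. Campos, M. Jenssen, M. Michelen, J. Sahasrabudhe, *The singularity probability of a random symmetric matrix is exponentially small*, J. Amer. Math. Soc. 38 (2025).

[CMMM] M. Campos, L. Mattos, R. Morris, N. Morrison, *On the singularity of random symmetric matrices*, Duke Math. J. 170 (2021).

[CTV] K. Costello, T. Tao, V. Vu, *Random symmetric matrices are almost surely nonsingular*, Duke Math. J. 135 (2006).

[FJ] A. Ferber, V. Jain, *Singularity of random symmetric matrices—a combinatorial approach to improved bounds*, Forum Math. Sigma 7 (2019).

[GZ] A. Guionnet, O. Zeitouni, *Concentration of the spectral measure for large matrices*, Electron. Commun. Probab. 5 (2000).

[Han] Y. Han, *On the rank of a random symmetric matrix in the large deviation regime*, preprint (2025).

[HSW] X. Hu, Z. Song, X. Wu, *Sharp singularity asymptotics for discrete random matrices*, arXiv:2609.39463.

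[JSS] V. Jain, A. Sah, M. Sawhney, *Singularity of discrete random matrices*, Geom. Funct. Anal. 31 (2021).

[KKS] J. Kahn, J. Komlós, E. Szemerédi, *On the probability that a random ±1-matrix is singular*, J. Amer. Math. Soc. 8 (1995).

[Liv] G. Livshyts, *The smallest singular value of heavy-tailed not necessarily i.i.d. random matrices via random rounding*, J. Anal. Math. 145 (2021).

[LYY] H. Liang, K. Yu, T. Yu, *Exponential singularity and rank bounds for random symmetric matrices*, arXiv:2610.39424.

[Ng] H. Nguyen, *Inverse Littlewood–Offord problems and the singularity of random symmetric matrices*, Duke Math. J. 161 (2012).

[NW] H. Nguyen, M. M. Wood, *Random integral matrices: universality of surjectivity and the cokernel*, Invent. Math. 228 (2022).

[RS] O. Regev, N. Stephens-Davidowitz, *A reverse Minkowski theorem*, Ann. of Math. 199 (2024); arXiv:1611.05979.

[Rud] M. Rudelson, *Invertibility of random matrices: norm of the inverse*, Ann. of Math. 168 (2008).

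[RV] M. Rudelson, R. Vershynin, *The Littlewood–Offord problem and invertibility of random matrices*, Adv. Math. 218 (2008).

[Tik] K. Tikhomirov, *Singularity of random Bernoulli matrices*, Ann. of Math. 191 (2020).

[TV] T. Tao, V. Vu, *Inverse Littlewood–Offord theorems and the condition number of random discrete matrices*, Ann. of Math. 169 (2009).

[Ver] R. Vershynin, *Invertibility of symmetric random matrices*, Random Structures Algorithms 44 (2014).

[Vu] V. Vu, *Recent progress in combinatorial random matrix theory*, Probab. Surv. 18 (2021).
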